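\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{propn}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vf}{\varphi}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hg}{\operatorname{ht}}
\renewcommand{\Re}{\operatorname{Re}}
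\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The modular double of the Macdonald--Koornwinder operators]
{Orthogonality and completeness for the modular double of the
Macdonald--Koornwinder operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $b$-Racah--Wigner coefficients of Ponsot and Teschner form the kernel of a
unitary transformation that diagonalizes two commuting Askey--Wilson operators
with $|q|=1$. We construct the corresponding kernel for every irreducible root
system, including the five-parameter system $C^\vee C_n$, and for every $b>0$.
It is shown to be self-dual and to satisfy orthogonality and completeness
relations with an explicit measure. This solves the spectral problem of the
hyperbolic Ruijsenaars--van Diejen systems for all root systems, and proves that
their scattering factorizes.
\end{abstract}

\maketitle

\section{Introduction}

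Harmonic analysis on noncompact quantum groups with $|q|=1$ leads to finite
difference operators whose shifts are imaginary. No general theory decides when
such an operator is self-adjoint, or when two of them that commute formally have
a joint spectral resolution. Ponsot and Teschner \cite{PT} solved the spectral
problem for the Casimir operators on tensor products of a continuous series of
representations of $\mathcal U_q(\mathfrak{sl}(2,\BR))$. The outcome was a
unitary kernel invariant under $b\to b^{-1}$, the $b$-Racah--Wigner
coefficients. It is now known as the fusion kernel of Liouville theory, see
\cite{Eb,BGKRX}. As a special function it is a joint eigenfunction of an
Askey--Wilson operator and of the modular dual of that operator. In this form it
was found independently by Ruijsenaars \cite{R3}; the two functions are compared
in \cite{Ro}.

These results play the role that the Jacobi transform plays for symmetric spaces
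of rank one. In higher rank the Jacobi transform is replaced by the spherical
transform of Harish-Chandra and its extension to arbitrary multiplicities
\cite{Op}. The Askey--Wilson operator is replaced by the commuting operators of
Macdonald, Koornwinder and van Diejen \cite{Ma,Ko,vD}. For $|q|<1$ their
eigenfunctions are well understood for all root systems \cite{Che,St}. For
$|q|=1$ they are the Hamiltonians of the relativistic Calogero--Moser systems of
hyperbolic type. The problem of realizing them as commuting self-adjoint
operators goes back to the introduction of these systems \cite{R1}.

For the root systems $A_n$ this problem has been solved. Halln\"as and
Ruijsenaars constructed the eigenfunctions as iterated integrals \cite{HR}.
Orthogonality and completeness were proved by Belousov, Derkachov, Kharchev and
Khoroshkin \cite{BDKK,BK}; see also \cite{DKKSS}. The analogous statement for
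the Toda chain underlies the decomposition of tensor products for
$\mathcal U_q(\mathfrak{sl}(n,\BR))$ \cite{SS}. These works rest on integral
representations that proceed by induction on $n$. To our knowledge, no other
root system of rank at least two has been treated. For the exceptional ones,
even the existence of eigenfunctions at generic couplings was open.

The present paper treats all root systems at once, together with the
five-parameter family $C^\vee C_n$, whose member $n=1$ is the case of
\cite{PT,R3}. For every $b>0$ we construct a meromorphic joint eigenfunction of
the operators for $b$ and for $b^{-1}$. We show that it is symmetric in the
geometric and the spectral variable, and that it defines a unitary
transformation (Theorem \ref{main}). The Plancherel measure and the scattering
matrix are explicit products of double sine functions over the roots. We cover
both real couplings and the complex couplings that occur in \cite{PT}.

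No recursive integral representation is used. Far inside a Weyl chamber the
eigenfunction ought to be a sum of products of a $q$-series and a
$\tilde q$-series, as is familiar for nonreal $b$ in rank one \cite{BRS} and in
gauge theory \cite{BDP}. For real $b$ these series have small denominators, and
they say nothing about the walls of the chamber. We overcome this in three
steps. First, for a dense set of real couplings both series reduce to
Baker--Akhiezer functions of Chalykh \cite{Ch}, and the continuation across the
walls is elementary. In rank one such couplings were studied in \cite{R2}.
Second, a contour integral transports the continuation to all couplings when
$b^2$ is a quadratic irrational. Unitarity then follows from duality and from
scattering theory, a device used in rank one in \cite{R3}. Third, unitarity is
turned into bounds in which the small denominators no longer appear. These
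bounds allow us to pass to every $b$.

Section 2 introduces the operators, and Section 3 states the result. The
eigenfunctions are constructed in Section 4 and unitarity is proved in
Section 5, in both cases for quadratic irrational $b^2$. Section 6 removes this
restriction. Appendix A contains the estimates from complex analysis on which
the argument depends. Appendix B lists what is needed about special functions.

\section{Preliminaries}

Throughout, $b>0$ and $Q=b+b^{-1}$. We put $q=e^{2\pi ib^2}$, which is the square
of the parameter used in \cite{PT}. The functions $\Ga_b$ and $S_b$ are recalled
in Appendix B. The letter $C$ denotes constants.

\subsection{Root systems}

Let $V$ be a Euclidean space of dimension $n$, with the scalar product extended
bilinearly to $V_\BC$. We consider pairs of root systems $R$ and
$\hat R=\{\hat\al;\al\in R\}$ in $V$ of two kinds.
\begin{itemize}
\item[(I)] $R$ is reduced and irreducible, and $\hat\al=2\al/\ip\al\al$.
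\item[(II)] $R=\{\pm e_i,\ \pm e_i\pm e_j\}\subset\BR^n$, and $\hat\al=\al$. This
is the case $C^\vee C_n$.
\end{itemize}
The roots $\pm e_i$ in (II) are called \emph{special}, and all other roots
\emph{ordinary}.

Let $W$ be the Weyl group, $r_\al$ the reflection in $\al$, and $w_0$ the longest
element. Let $\CQ^+$ be the monoid generated by the positive roots, and $\hg$
the height. We write
\[
V^+_r=\{x\in V;\ \ip\al x>r\text{ for all }\al>0\},\qquad V^+=V^+_0 .
\]
Let $L$ be the lattice dual to $\BZ R$, and $\om_1,\dots,\om_n$ its basis dual
to the simple roots. Let $\Sigma\subset L$ be the set of roots of $\hat R$ of
minimal length. For $\nu\in\Sigma$ one has $|\ip\al\nu|\le1$, except that
$\ip\al\nu=\pm2$ if $\al$ is ordinary and $\nu=\pm\hat\al$. For $x\in V_\BC$ we
use the coordinates
\[
s_\al=i\ip\al x,\qquad z^\al=e^{2\pi ibs_\al}=e^{-2\pi b\ip\al x}.
\]
The point $z=0$ is the one where $z^\al=0$ for all simple roots $\al$.

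\subsection{Couplings}

Put $F_\al=\{0\}$ if $\al$ is ordinary, and
$F_\al=\{0,\frac b2,\frac1{2b},\frac Q2\}$ if $\al$ is special. A system of
\emph{couplings} consists of complex numbers $g_{\al,\eta}$, $\eta\in F_\al$,
that depend on $\al$ only through its $W$-orbit. The dual couplings, attached to
$\hat R$, are $\hat g=g$ on ordinary roots and
\begin{equation}\label{dualg}
\hat g_0=\frac12\Bigl(\sum_\eta g_\eta-Q\Bigr),\qquad
\hat g_\eta=g_0+g_\eta-\hat g_0\quad(\eta\ne0)
\end{equation}
on special roots. This is a real linear involution in the variables
$g_\eta-Q/2$, and it fixes the point $g_\eta=\eta$. A hat on any object means
that $(R,g)$ is replaced by $(\hat R,\hat g)$.

Define
\begin{equation}\label{cdef}
c_\al(s)=\prod_{\eta\in F_\al}\frac{S_b(\eta+s)}{S_b(g_{\al,\eta}+s)},\qquad
E_\al(s)=\prod_{\eta\in F_\al}
\frac1{\Ga_b(Q-g_{\al,\eta}+s)\Ga_b(Q-g_{\al,\eta}-s)},
\end{equation}
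and put $c(x)=\prod_{\al>0}c_\al(s_\al)$ and $E(x)=\prod_{\al>0}E_\al(s_\al)$.
The function $E$ is entire and $W$-invariant. We will also need
\begin{equation}\label{Mdef}
M_\al(s)=\frac1{c_\al(s)E_\al(s)}
=\prod_{\eta\in F_\al}
\frac{\Ga_b(g_{\al,\eta}+s)\Ga_b(Q-g_{\al,\eta}+s)}{S_b(\eta+s)} .
\end{equation}

\begin{defn}
The couplings are called admissible if, on each $W$-orbit of roots, either all
$g_\eta$ and $\hat g_\eta$ lie in the interval $(0,Q)$, or all $g_\eta$ lie on
the line $\frac Q2+i\BR$.
\end{defn}

Admissibility is preserved by duality. For admissible couplings and imaginary
$s$ one has $|c_\al(-s)|=|c_\al(s)|$. The weight $\De(x)=|c(x)|^{-2}$ on $V$ is
then $W$-invariant.

\subsection{Finite difference operators}

For $\nu\in L$ let $T_\nu f(x)=f(x-ib\nu)$, so that $T_\nu$ replaces $s_\al$ by
$s_\al+b\ip\al\nu$. Put
\begin{equation}\label{Adef}
a_\al(s)=\frac{c_\al(s)}{c_\al(s+b)}
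=\prod_{\eta\in F_\al}\frac{\sin\pi b(g_{\al,\eta}+s)}{\sin\pi b(\eta+s)},
\qquad
A_\nu(x)=\prod_{\substack{\al\in R\\ \ip\al\nu>0}}\
\prod_{j=0}^{\ip\al\nu-1}a_\al(s_\al+jb).
\end{equation}
For dominant $\mu\in L$ let $p_\mu(\la)=\sum_{\nu\in W\mu}e^{2\pi b\ip\la\nu}$.
The following is the standard construction of the Macdonald--Koornwinder
operators from the affine Hecke algebra. It is due to Cherednik and, in case
(II), to van Diejen and Noumi; see \cite[Chapter 4]{Ma} and \cite{Che,vD}.

\begin{propn}\label{ops}
There are commuting $W$-invariant operators $D_\mu=\sum_\nu A_{\mu,\nu}T_\nu$,
labelled by the dominant $\mu\in L$, with the following properties.
\begin{enumerate}
\item The sum runs over the $\nu\in L$ in the convex hull of $W\mu$, and
$A_{\mu,\nu}=A_\nu$ for $\nu\in W\mu$.
\item Each $A_{\mu,\nu}$ is a Laurent polynomial in $z$, with coefficients
entire in $g$ and continuous in $(b,g)$, divided by a product of factors
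$1\pm q^{k/2}z^\al$. It is regular at $z=0$.
\item The operator $D^\circ_\mu=c^{-1}D_\mu c$ reduces to
$\sum_{\nu\in W\mu}T_\nu$ at $z=0$.
\item For $W\mu=\Sigma$ the operator $D_\mu$ equals
\begin{equation}\label{Ddef}
D=\sum_{\nu\in\Sigma}A_\nu T_\nu+U,\qquad
U=\sum_{\nu\in\Sigma}\bigl(A_\nu|_{z=0}-A_\nu\bigr).
\end{equation}
\end{enumerate}
\end{propn}

We write $D^\circ$ and $p$ for $D_\mu^\circ$ and $p_\mu$ in the last case. The
coefficients of $D^\circ_\mu$ are again rational in $z$. They are bounded on the
tube $\Re x\in V^+_r$ as soon as $r>\max|\Im g|$, and those with $\nu\in W\mu$
are bounded away from zero there.

A tilde means that $b$ is replaced by $b^{-1}$. This does not change $c$ or $E$.
The functions $\tilde z^\al$ are invariant under all $T_\nu$, and the $z^\al$
under all $\tilde T_\nu$. Hence the operators $D_\mu$ and $\tilde D_{\mu'}$
commute. Together they form the modular double.

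\begin{lem}\label{refl}
The operators $D^\circ$ and $U$ do not change if one
\begin{itemize}
\item[(a)] replaces $g_\eta$ by $Q-g_\eta$ for all $\eta$ on one $W$-orbit of
roots, or
\item[(b)] adds integer multiples of $b^{-1}$ to the couplings, the four integers
on the special roots having an even sum.
\end{itemize}
In particular, $U$ is real on $V$ for admissible couplings.
\end{lem}

\begin{proof}
By continuity we may assume that $b^2$ is irrational. For $\nu\in\Sigma$ the
coefficient of $T_\nu$ in $D^\circ$ is the product of the factors
$a_\al(\xi)a_\al(-\xi-b)$ with $\al>0$, $\xi=s_\al-jb$ and
$1\le j\le-\ip\al\nu$. The couplings enter it through
\[
2\sin\pi b(g+\xi)\,\sin\pi b(g-\xi-b)=\cos\pi b(2\xi+b)-\cos\pi b(2g-b),
\]
which is invariant under (a) and (b). It remains to consider $U$.

Let $\nu=\hat\al\in\Sigma$. The roots $\be\ne\al$ with $\ip\be\nu>0$ come in
pairs $\be$, $\be'=-r_\al\be$. So $A_\nu$ contains an even number of factors from
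each ordinary orbit, and (b) leaves it unchanged.

Let $U'$ result from $U$ by (a). Then $U-U'$ is a $W$-invariant rational function
of $z$ with at most simple poles. It has none on the divisors $z^\be=1$, nor on
$z^\be=-1$ for special $\be$, since these are fixed by a reflection. Any other
pole comes from a single term $A_\nu$, $\nu=\hat\al$. It lies at $s_\al\equiv-b$
if $\al$ is ordinary and at $2s_\al\equiv-b$ if $\al$ is special, the congruences
being modulo $b^{-1}$.

On such a divisor $s_\be+s_{\be'}\equiv-b$ for each of the above pairs. Moreover
$s_\al+(s_\al+b)\equiv-b$ in the ordinary case, and $s_\al+s_\al\equiv-b$ in the
special case. Now $\xi+\xi'=-b+j/b$ implies
\[
\sin\pi b(Q-g+\xi)=(-1)^j\sin\pi b(g+\xi').
\]
Each of these signs occurs twice or four times, so (a) does not change the
residue of $A_\nu$. Thus $U-U'$ is a $W$-invariant Laurent polynomial that
vanishes at $z=0$, and therefore zero.

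Finally, on $V$ the complex conjugate of $A_\nu$ is $A_{-\nu}$ taken with the
couplings $\bar g$. For admissible couplings $\bar g$ arises from $g$ by
operations (a).
\end{proof}

\section{The eigenfunction transformation}

The substitution $b\to b^{-1}$ merely exchanges the two families of operators,
so it is no restriction to take $b\le1$. For a function $h$ on $V^+$ we put
$h_t=e^{-2\pi itp}h$ and
\begin{equation}\label{free}
(\CF_+h)(x)=\int_{V^+}e^{2\pi i\ip\la x}h(\la)\,d\la,\qquad
(\CF_-h)(x)=\int_{V^+}e^{2\pi i\ip{w_0\la}x}\,
\frac{\hat c(-\la)}{\hat c(\la)}\,h(\la)\,d\la .
\end{equation}
The rest of the paper is devoted to the following result.

\begin{thm}\label{main}
Let $R$ be of type {\rm(I)} or {\rm(II)}, let $0<b\le1$, and let $g$ be
admissible. There is a meromorphic function $\Phi(x,\la)$ on
$V_\BC\times V_\BC$ with the following properties.
\begin{itemize}
\item[(i)] $E(x)\hat E(\la)\Phi(x,\la)$ is entire, is $W$-invariant in each
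variable, and depends continuously on $(b,g)$.
\item[(ii)] For all dominant $\mu\in L$ one has, in the variable $x$,
\[
D_\mu\Phi=p_\mu(\la)\Phi,\qquad \tilde D_\mu\Phi=\tilde p_\mu(\la)\Phi .
\]
\item[(iii)] $\Phi(x,\la)=\hat\Phi(\la,x)$.
\item[(iv)] The map defined for $h$ of compact support in $V^+$ by
\begin{equation}\label{Fdef}
(\CF h)(x)=\int_{V^+}\frac{\Phi(x,\la)}{c(x)\,\hat c(\la)}\,h(\la)\,d\la
\end{equation}
extends to a unitary operator on $L^2(V^+)$.
\item[(v)] For every $h\in L^2(V^+)$ one has
$\|\CF h_t-\CF_\pm h_t\|_{L^2(V^+)}\to0$ as $t\to\pm\infty$.
\end{itemize}
\end{thm}

The functions $f_h=c\,\CF h$, with $h\in L^2$ of compact support in $V^+$, will be
called \emph{wave packets}. They are $W$-invariant and meromorphic, and
$D_\mu f_h=f_{p_\mu h}$. Since the $p_\mu$ separate the points of $V^+$, parts
(ii) and (iv) give the following.

\begin{cor}
The operators $D_\mu$ and $\tilde D_\mu$ are essentially self-adjoint and
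positive on the wave packets in $L^2(V^+,|c|^{-2}dx)$. Their closures commute
strongly, and their joint spectrum is simple and is given by Lebesgue measure on
$V^+$. In the sense of distributions on $V^+\times V^+$,
\begin{align*}
\int_{V^+}\overline{\Phi(x,\la)}\,\Phi(x,\la')\,\frac{dx}{|c(x)|^2}
&=|\hat c(\la)|^2\,\de(\la-\la'),\\
\int_{V^+}\overline{\Phi(x,\la)}\,\Phi(x',\la)\,\frac{d\la}{|\hat c(\la)|^2}
&=|c(x)|^2\,\de(x-x').
\end{align*}
\end{cor}

\begin{rem}
By (iv) and (v) the wave operators of $D$ exist and are complete. The scattering
matrix $\hat c(-\la)/\hat c(\la)$ is a product of rank one amplitudes over the
positive roots.
\end{rem}

\begin{rem}
In case (II) with $n=1$ one has $\prod_\eta S_b(\eta+s)=S_b(2s)$. For couplings on
$\frac Q2+i\BR$ the weight is then $4\sinh(2\pi bx)\sinh(2\pi x/b)$. This is the
measure in the orthogonality relation of the $b$-Racah--Wigner coefficients
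\cite{PT}. Some condition on real couplings is necessary, since bound states can
occur already for $n=1$ \cite{R3}.
\end{rem}

\begin{rem}
For root systems with two root lengths there is a variant of the operators in
which $q$ depends on the length of the root. It is not considered here.
\end{rem}

\section{Construction of the eigenfunctions}

In this section $b^2$ is a quadratic irrational, and hence so is $b^{-2}$. The
couplings are arbitrary complex numbers.

\subsection{Power series solutions}

For generic $\la$ one has $p(\la+ib\be)\ne p(\la)$ for all $\be\ne0$ in $\CQ^+$.
The equation $D^\circ f=p(\la)f$ therefore has a unique formal solution
\[
e^{2\pi i\ip\la x}G(x,\la),\qquad
G(x,\la)=\sum_{\be\in\CQ^+}G_\be(\la)z^\be,\quad G_0=1 .
\]
By commutativity and uniqueness it satisfies $D_\mu^\circ f=p_\mu(\la)f$ for all
$\mu$.

\begin{propn}\label{conv}
Let $g$ range over a bounded set, and let $\Om\subset V^+$ be compact. There are
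$r$ and $C$ such that all $G_\be$ are holomorphic in $(\la,g)$ and satisfy
$|G_\be(\la)|\le C^{\hg\be}$ whenever $\Re\la\in W(V^+_r\cup\Om)$.
\end{propn}

\begin{proof}
Let $\Re\la\in wV^+$, and consider the map from the torus $V/\BZ R$ to $\BC^n$
with components
\[
P_j(\theta)=e^{-2\pi b\ip\la{w\om_j}}\,p_{\om_j}(\la+i\theta/b).
\]
We claim that
\begin{equation}\label{emb}
\max_j|P_j(\theta)-P_j(0)|\ge C^{-1}\operatorname{dist}(\theta,\BZ R).
\end{equation}
If $\Re\la\in wV^+_r$ with $r$ large, then $P$ is uniformly $C^1$-close to the
embedding $\theta\mapsto(e^{2\pi i\ip\theta{w\om_j}})_j$, which gives
\eqref{emb}. For $\Re\la\in w\Om$ recall that the $p_{\om_j}$ are coordinates on
the quotient of the complex torus $V_\BC/ib^{-1}\BZ R$ by $W$. As $\Re\la$ has
trivial stabilizer, $P$ is an injective immersion, and \eqref{emb} follows by
compactness.

Let $\|u\|$ denote the distance from $u$ to $\BZ$. For $\theta=b^2\be$ the right
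side of \eqref{emb} is at least $C^{-1}\|b^2\hg\be\|$. The equation for
$D^\circ_{\om_j}$ has the form
\[
\bigl(p_{\om_j}(\la+ib\be)-p_{\om_j}(\la)\bigr)G_\be
=\sum_{\ga<\be}d_{j,\be,\ga}\,G_\ga,\qquad
|d_{j,\be,\ga}|\le C^{\hg(\be-\ga)}\,\bigl|e^{2\pi b\ip\la{w\om_j}}\bigr| .
\]
The bound holds because $|q|=1$, the coefficients are holomorphic near $z=0$, and
the shifts lie in the convex hull of $W\om_j$. Choosing the best $j$ we see that
$G_\be$ is holomorphic and that
\[
|G_\be|\le\|b^2\hg\be\|^{-1}\sum_{\ga<\be}C^{\hg(\be-\ga)}|G_\ga| .
\]

Let $N=\hg\be$. There are at most $(2n)^N$ increasing chains from $0$ to $\be$,
and the heights along a chain are distinct. Hence
$|G_\be|\le C^N\prod_{k=1}^N\|kb^2\|^{-1}$. Since $b^2$ is a quadratic
irrational, the points $kb^2$, $0\le k\le N$, have mutual distances at least
$(CN)^{-1}$ modulo $\BZ$. The $j$-th smallest of the numbers $\|kb^2\|$ is thus
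at least $j/(2CN)$. So the product is at most $(2CN)^N/N!\le(2eC)^N$.
\end{proof}

The same applies to $\tilde G$. After enlarging $r$, the expression
\begin{equation}\label{series}
\Phi^0(x,\la)=c(x)\sum_{w\in W}\hat c(w\la)\,e^{2\pi i\ip{w\la}x}\,
G(x,w\la)\,\tilde G(x,w\la)
\end{equation}
converges for $\Re x\in V_r^+$ and $\la$ as in Proposition \ref{conv}. It
satisfies the equations in Theorem \ref{main}(ii), because $\tilde G$ is
invariant under the $T_\nu$ and $G$ under the $\tilde T_\nu$. We have to show
that it extends across the walls as a $W$-invariant function.

\subsection{Elementary solutions}

Write $\eta\in F_\al$ as $\eta=\frac12(\ep b+\ep'b^{-1})$ with
$\ep,\ep'\in\{0,1\}$. For a system of integers $m=(m_{\al,\eta})$, constant on
$W$-orbits, let $\hat m$ be its image under the linear part of the map
$g\mapsto\hat g$. We call $m$ \emph{even} if all entries of $m$ and $\hat m$ are
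positive even integers. Couplings other than $g$ will be shown as subscripts.

We use the following result on Baker--Akhiezer functions \cite{Ch}, see also
\cite[Section 3]{CE}.

\begin{thm}[Chalykh]\label{BA}
Let $m$ be even and $\ka_{\al,\eta}=\eta-m_{\al,\eta}b$. Then
\[
\psi(x,\la)=c_\ka(x)\,\hat c_\ka(\la)\,e^{2\pi i\ip\la x}\,G_\ka(x,\la)
\]
is the product of $e^{2\pi i\ip\la x}$ with a Laurent polynomial in the
$z^\al$ and the $e^{-2\pi b\ip{\hat\al}\la}$. It satisfies
\[
\psi(wx,w\la)=\psi(x,\la)=\hat\psi(\la,x),\qquad w\in W.
\]
On each line in the $x$-space parallel to a root $\al$, and for each
$\eta\in F_\al$, it takes equal values at the two points
\begin{equation}\label{quasi}
s_\al=\pm ub+vb^{-1},\qquad u\in\tfrac\ep2+\BZ,\quad |u|\le m_{\al,\eta},\quad
v\in\tfrac{\ep'}2+\BZ .
\end{equation}
\end{thm}

In the usual notation these couplings are $t=q^{-m}$ on ordinary roots. On
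special roots they give Koornwinder parameters of the form $q^{-m}$,
$q^{1/2-m}$, $-q^{-m}$, $-q^{1/2-m}$, with four values of $m$. The assertions
are rational identities in $q^{1/2}$ between the coefficients $G_\be$, and so
they hold whenever $q$ is not a root of unity.

We call the couplings $g$ \emph{elementary} if
\begin{equation}\label{elem}
g_{\al,\eta}=\eta+(1-\ep+m_{\al,\eta})\,b-m'_{\al,\eta}\,b^{-1}
\end{equation}
with $m$ and $m'$ even. By \eqref{dualg} the dual couplings are then elementary,
with integers $\hat m$ and $\hat m'$.

\begin{lem}\label{dense}
The elementary couplings are dense among the real couplings.
\end{lem}

\begin{proof}
Fix an open interval. Since $b^2$ is irrational, the set of $k\in4\BZ$ such that
$kb-k'b^{-1}$ lies in this interval for some $k'\in4\BZ$ has bounded gaps, and
$k'=b^2k+O(1)$. On ordinary roots take $m$ large. On special roots take
$m=(3N,N,N,N)+O(1)$ with $N$ large. The vector $(3,1,1,1)$ is fixed by duality,
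so $m$ and $m'$ are even.
\end{proof}

A holomorphic function on a tube domain is said to have \emph{cubic growth} if it
is bounded by $C\exp(C|\Im x|^3)$ whenever $\Re x$ stays in a compact set.

\begin{propn}\label{elemprop}
For elementary couplings, $E(x)\hat E(\la)\Phi^0(x,\la)$ is the restriction of an
entire function $\vf$ of cubic growth. It is $W$-invariant in each variable and
satisfies $\vf(x,\la)=\hat\vf(\la,x)$.
\end{propn}

\begin{proof}
Put $\ka=\eta-mb$ and $\ka'=\eta-m'b^{-1}$. Then
\[
Q-g=\ka+(1-\ep'+m')\,b^{-1},\qquad g=\ka'+(1-\ep+m)\,b .
\]
On special roots the integers in brackets have even sums. Lemma \ref{refl},
applied for $b$ and for $b^{-1}$, gives $G=G_\ka$ and $\tilde G=\tilde G_{\ka'}$.
Let $\psi$ and $\tilde\psi$ be the functions of Theorem \ref{BA} for $(b,m)$ and
$(b^{-1},m')$, and put
\[
\Xi=e^{-2\pi i\ip\la x}\,\psi\,\tilde\psi,\qquad
\de(x)=\frac{c_\ka(x)c_{\ka'}(x)}{c(x)}
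=\prod_{\al>0}\ \prod_{\eta\in F_\al}\
\prod_{k=-m_{\al,\eta}}^{m_{\al,\eta}-\ep}2\sin\pi b(s_\al+\eta+kb).
\]
The last equality follows from the functional equation of $S_b$. The product
over $k$ is odd in $s_\al$ for $\eta=0$ and even otherwise, so $\de$ is
anti-invariant under $W$. The term $w=1$ of \eqref{series} equals
$\Xi/(\de\hat\de)$. Hence
\begin{equation}\label{alt}
\de(x)\,\hat\de(\la)\,\Phi^0(x,\la)=\sum_{w\in W}\det(w)\,\Xi(x,w\la)
=\sum_{w\in W}\det(w)\,\Xi(wx,\la).
\end{equation}
This gives a meromorphic continuation of $\Phi^0$ with the required symmetries.

The zeros of $\de$ are simple. They lie on the hyperplanes $s_\al=ub+vb^{-1}$
with $u,v$ as in \eqref{quasi}. Changing the sign of $u$ along a line parallel
to $\al$ is a translation by an element of $ibL$. It preserves $\psi$ by
Theorem \ref{BA}, and it preserves the Laurent polynomial
$e^{-2\pi i\ip\la x}\tilde\psi$. It therefore preserves $\Xi$. If
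$|v|\le m'_{\al,\eta}$, the same holds for a change of the sign of $v$. In that
case $\Xi(r_\al x,\la)=\Xi(x,\la)$ on the hyperplane. As this is true for every
root, the terms $w$ and $wr_\al$ in the last sum in \eqref{alt} cancel there.

On the remaining hyperplanes $|v|\ge m'+1-\ep'/2$ and $|u|\le m-\ep/2$. Since
$Q-g=(\ep/2-m)b+(m'+1-\ep'/2)b^{-1}$, this means that
\[
\pm s_\al\in Q-g_{\al,\eta}+b\BZ^{\ge0}+b^{-1}\BZ^{\ge0},
\]
and so $E$ vanishes on them. The same argument applies to $\la$. Hence $\vf$ is
entire. The product $\de\hat\de\vf$ has cubic growth by \eqref{alt}. By the
maximum principle this persists when the sines are divided out one at a time.
\end{proof}

\subsection{Interpolation in the couplings}

\begin{propn}\label{entire}
There is an entire function $\vf(x,\la;g)$ of $x$, $\la$ and $g$ that agrees with
$E\hat E\Phi^0$ in the domains given by Proposition \ref{conv}. It has cubic
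growth in $(x,\la)$, is $W$-invariant in each variable, and satisfies
$\vf(x,\la;g)=\hat\vf(\la,x;\hat g)$.
\end{propn}

\begin{proof}
Let $g$ range over a large polydisc centred at $0$, and choose $r$ accordingly.
Extend $\vf^0=E\hat E\Phi^0$ by $W$-invariance in $x$ to the set where $\Re x$
and $\Re\la$ lie in $WV_r^+$. There it is holomorphic in all variables and has
cubic growth uniformly in $g$, by Proposition \ref{conv} and Appendix B.

Fix $v\in V^+$ and a ball $B\subset V$ centred at $0$. Choose $a$ so large that
$B\pm av\subset\pm V_r^+$. Let $\Gamma$ be the positively oriented boundary of
the strip $|\Re\zeta|<a$. For $\Re x,\Re\la\in B$ define
\begin{equation}\label{interp}
\vf(x,\la;g)=\frac1{(2\pi i)^2}\int_\Gamma\int_\Gamma
\vf^0(x+\zeta v,\la+\zeta'v;g)\,e^{-\zeta^4-\zeta'^4}\,
\frac{d\zeta}{\zeta}\,\frac{d\zeta'}{\zeta'} .
\end{equation}
This function is holomorphic in all variables and has cubic growth. For
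elementary $g$, Cauchy's theorem shows that it is the function of
Proposition \ref{elemprop}.

By Lemma \ref{dense}, a holomorphic function of $g$ that vanishes at all
elementary points of the polydisc is zero. So every identity that is holomorphic
in $g$ and true at these points is true throughout. This applies to the
independence of \eqref{interp} of the choices made, to its agreement with
$E\hat E\Phi^0$, and to its symmetries. Exhausting by balls and polydiscs
completes the proof.
\end{proof}

We put $\Phi=\vf/(E\hat E)$. By analytic continuation it satisfies the equations
in Theorem \ref{main}(ii).

\section{Orthogonality and completeness}

From now on $b\le1$ and the couplings are admissible.

\subsection{Partial integration}

In this subsection $b^2$ need not be a quadratic irrational. Fix
$r>1+\max|\Im g|$. To measure functions that have poles near the walls we use
the weight
\begin{equation}\label{weight}
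\varrho(x)=\prod_{\al>0}\varrho_\al(s_\al),\qquad
\varrho_\al(s)=\begin{cases}|c_\al(s)|^{-1},&|\Im s|>r,\\
|E_\al(s)|,&|\Im s|\le r.\end{cases}
\end{equation}
Let $\cD$ be the space of $W$-invariant functions $f$ such that $Ef$ is entire
and
\[
\|f\|_Y=\sup_{y\in V,\ |y|\le Y}\|(\varrho f)(\cdot+iy)\|_{L^2(V)}<\infty
\qquad\text{for all }Y.
\]
Different values of $r$ give equivalent norms. On $V$ one has
$\De\le C\varrho^2$.

\begin{propn}\label{green}
For $f_1,f_2\in\cD$ one has
\[
\int_V(Df_1)\,\overline{f_2}\,\De\,dx=\int_Vf_1\,\overline{Df_2}\,\De\,dx .
\]
\end{propn}

\begin{proof}
Write $f^*(x)=\overline{f(\bar x)}$, and $F^*(s)=\overline{F(-\bar s)}$ for
functions of $s$. Fix $\nu\in\Sigma$. From each pair $\pm\al$ choose a root with
$k_\al=\ip\al\nu\ge0$. Since $c_\al c_\al^*$ is even, the function
$\De_\nu=\De A_\nu$ has the continuation
\[
\De_\nu(x)=\prod_\al\frac1{c_\al(s_\al+k_\al b)\,c_\al^*(s_\al)},
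\]
the product being over the chosen roots. Consider
\[
I(x)=\De_\nu(x)f_1(x-ib\nu)f_2^*(x)
=(Ef_1)(x-ib\nu)\,(Ef_2)^*(x)\prod_\al M_\al(s_\al+k_\al b)M_\al^*(s_\al)
\]
for $\Im x$ near the segment from $0$ to $b\nu$. On that segment
$-k_\al b\le\Re s_\al\le0$.

We claim that $I$ is holomorphic there. Since $0<\Re g<Q$, the numerator of
\eqref{Mdef} has no poles with $\Re s\ge0$. The first zero of the denominator is
at $s=Q$ for ordinary roots, where $k_\al\le2$. It is at $s=Q/2$ for special
roots, where $k_\al\le1$. For $b<1$ the function $M_\al$ is therefore regular for
$0\le\Re s\le k_\al b$. For $b=1$ it may have a simple pole at $s=k_\al b$. In the
product $M_\al(s+k_\al b)M_\al^*(s)$ the two resulting poles are cancelled by the
zeros of $M_\al$ and $M^*_\al$ at the origin. This proves the claim.

The same observation bounds the factors with $|\Im s_\al|\le r$. For the others
we use \eqref{cest}. We obtain
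$|\De_\nu(x)|\le C\varrho(x-ib\nu)\varrho(\bar x)$. The $L^1$-norms of $I$ on the
planes $\Im x=y$ are thus bounded near the segment, and the contour may be moved
from $V$ to $V+ib\nu$. For real $x$ one has
$\De_\nu(x+ib\nu)=\overline{\De_\nu(x)}$. So each term $A_\nu T_\nu$ is
symmetric.

The function $E_\al$ has no zeros on the imaginary axis, so
$|\De_\nu|\le C\varrho^2$ on $V$. Hence the contribution of $U$ converges. It is
symmetric because $U$ is real by Lemma \ref{refl}.
\end{proof}

\begin{cor}\label{cons}
Let $\Om\subset V^+$ be compact. Let $h\mapsto f_h$ be a linear map from
$L^2(\Om)$ to $\cD$ with $\|f_h\|_0\le C\|h\|$ and $Df_h=f_{ph}$. Then
$\|f_{h_t}/c\|_{L^2(V^+)}$ does not depend on $t$.
\end{cor}

\begin{proof}
By Proposition \ref{green} the derivative of its square vanishes.
\end{proof}

\subsection{Unitarity}

Let $\la\in V^+$ and $\al>0$. Pairing $\nu$ with $r_\al\nu$ in
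$\sum_{\nu\in\Sigma}\ip\al\nu e^{2\pi b\ip\la\nu}$ shows that this sum is
positive. Hence $\nabla p(\la)\in V^+$. For $h\in C_c^\infty(V^+)$ let
$K\subset V^+$ be a compact neighbourhood of $\nabla p(\operatorname{supp}h)$.
Integration by parts gives, for all $N$ and bounded $y$,
\begin{equation}\label{nonstat}
|(\CF_+h_t)(x+iy)|\le C_N(|x|+|t|)^{-N}\qquad\text{if }x\notin tK,\ |t|\ge1 .
\end{equation}
By approximation, for every $h\in L^2(V^+)$ and every $r'$ the $L^2$-norm of
$\CF_+h_t$ outside $\pm V^+_{r'}$ tends to zero as $t\to\pm\infty$.

\begin{propn}\label{unit}
Let $b^2<1$ be a quadratic irrational, and let $\Om\subset V^+$ be compact. For
$h\in L^2(\Om)$ the wave packet $f_h$ lies in $\cD$, with
$\|f_h\|_Y\le C_Y\|h\|$. Parts {\rm(iv)} and {\rm(v)} of Theorem \ref{main} hold.
\end{propn}

\begin{proof}
The function $Ef_h$ is entire and has cubic growth. Take $r$ large. For
$\Re x\in V^+_r$, formula \eqref{series} gives
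\begin{equation}\label{packet}
\begin{aligned}
(\CF h)(x)&=\sum_{w\in W}\ \sum_{\be,\be'\in\CQ^+}z^\be\tilde z^{\be'}\,
(\CF_+k_{w,\be,\be'})(w^{-1}x),\\
k_{w,\be,\be'}(\la)&=\frac{\hat c(w\la)}{\hat c(\la)}\,
G_\be(w\la)\,\tilde G_{\be'}(w\la)\,h(\la).
\end{aligned}
\end{equation}
By Proposition \ref{conv} and the Plancherel formula, this series converges
absolutely in $L^2(V_r^+ +iy)$. The sum of the norms is at most
$Ce^{C|y|}\|h\|$. Lemma \ref{walls} in Appendix A now yields
$\|f_h\|_Y\le C_Y\|h\|$.

Replace $h$ by $h_t$ and let $t\to+\infty$. The bounds on the terms of
\eqref{packet} do not depend on $t$, so we may pass to the limit term by term.
By the remark after \eqref{nonstat}, the terms with $w\ne1$ tend to zero in
$L^2(V^+_r+iy)$. Those with $w=1$ tend to zero on every collar
$(V_r^+\setminus V^+_{r'})+iy$. If $(\be,\be')\ne(0,0)$ they tend to zero on all
of $V_r^+$, since $z^\be\tilde z^{\be'}$ is small on $V^+_{r'}$ for large $r'$.
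Hence $\CF h_t-\CF_+h_t\to0$ in $L^2(V_r^+)$. By the second part of
Lemma \ref{walls} and dominated convergence, $\CF h_t\to0$ in
$L^2(V^+\setminus V_r^+)$.

This proves (v) for $h\in L^2(\Om)$ and $t\to+\infty$. For $t\to-\infty$ the
surviving term is the one with $w=w_0$, and $\hat c(w_0\la)=\hat c(-\la)$.

Corollary \ref{cons} now gives $\|\CF h\|=\lim\|\CF h_t\|=\|h\|$. So $\CF$ extends
to an isometry, and (v) extends to all $h$. The same is true for $\hat\CF$. By
Proposition \ref{entire}, $\hat\CF$ is the transpose of $\CF$. The adjoint of
$\CF$ is therefore injective, and $\CF$ is unitary.
\end{proof}

\section{Arbitrary values of $b$}

The constants in Proposition \ref{conv} depend on the arithmetic of $b^2$. We
now use unitarity to replace them by constants that do not. In this section
$(b,g)$ ranges over a compact set of admissible parameters, and
$r>1+\max|\Im g|$ is fixed. An estimate is called \emph{uniform} if it holds with
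one constant for all parameters in this set for which $b^2$ is a quadratic
irrational.

\subsection{Uniform bounds}

\begin{propn}\label{unif}
For compact $\Om\subset V^+$ and each $Y$, the estimate
$\|f_h\|_Y\le C_Y\|h\|$, $h\in L^2(\Om)$, is uniform.
\end{propn}

\begin{proof}
Put
\[
P(Y)=\sup\bigl\{\|(\CF h)(\cdot+iy)\|_{L^2(V_r^+)};\ |y|\le Y,\
h\in L^2(\Om),\ \|h\|\le1\bigr\}.
\]
This is finite by Proposition \ref{unit}. All constants below are uniform.

We first use the difference equations. Given $y$, write $-y=\sum_jy_jw\om_j$ with
$w\in W$ and $y_j\ge0$. Let $y_j$ be the largest coefficient, and put
$\nu_0=w\om_j$. Let $\nu\ne\nu_0$ be a point of $L$ in the convex hull of
$W\om_j$; this includes $\nu=0$. Then $\ip{w\om_k}{\nu_0-\nu}\ge0$ for all $k$,
with strict inequality for $k=j$. Hence $\ip y{\nu_0-\nu}\le-|y|/C$. So there are
$Y_0$ and $\sigma>0$ such that
\[
|y+b(\nu_0-\nu)|\le|y|-\sigma\qquad\text{for }|y|\ge Y_0 .
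\]
Evaluate the equation $D^\circ_{\om_j}\CF h=\CF(p_{\om_j}h)$ at the point
$x+iy+ib\nu_0$, and solve it for the term $\nu=\nu_0$. The coefficient of this
term is bounded away from zero for $x\in V_r^+$, and the others are bounded. It
follows that $P(Y)\le\max(P(Y_0),CP(Y-\sigma))$ for $Y\ge Y_0$, whence
$P(Y)\le Ce^{CY}P(Y_0)$. By Lemma \ref{walls},
\begin{equation}\label{doubling}
\|f_h\|_Y\le C_Y\,P(Y_0)\,\|h\| .
\end{equation}

Next let $\|h\|\le1$ and $|y|\le Y_0$. Apply Lemma \ref{twoconst} to $\CF h$ around
each point $x\in V_r^+$, square, integrate over $x$, and use H\"older's
inequality. The result is
\[
\|(\CF h)(\cdot+iy)\|_{L^2(V_r^+)}
\le C\,\|\CF h\|_{L^2(V^+)}^\theta\,\|f_h\|_{Y_0+1}^{1-\theta}.
\]
By unitarity and \eqref{doubling} we get $P(Y_0)\le CP(Y_0)^{1-\theta}$. So
$P(Y_0)$ is uniformly bounded, and the claim follows from \eqref{doubling}.
\end{proof}

\begin{cor}\label{normal}
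The entire functions $\vf(x,\la)$ are uniformly bounded on compact subsets of
$V_\BC\times V_\BC$.
\end{cor}

\begin{proof}
Let $\Om\subset V^+$ be a cube. One has
$Ef_h=\int_\Om\vf(\cdot,\la)\,(\hat c\hat E)(\la)^{-1}h(\la)\,d\la$. By
Proposition \ref{unif} and the mean value inequality,
$\|\vf(x,\cdot)\|_{L^2(\Om)}$ is uniformly bounded for $x$ in compact sets. By
duality the same holds with the variables exchanged. Lemma \ref{cross} applies.
\end{proof}

\subsection{Uniform scattering}

The next estimate is a variant of Cook's argument.

\begin{propn}\label{cook}
For $h\in C_c^\infty(V^+)$ and $\pm t\ge1$ one has the uniform estimate
\[
\|\CF h_t-\CF_\pm h_t\|^2_{L^2(V^+)}\le C/|t| .
\]
\end{propn}

\begin{proof}
Put $u_t=\CF h_t$ and $v_t=\CF_\pm h_t$, and let $D_0=\sum_{\nu\in\Sigma}T_\nu$.
Let $\chi$ be smooth with bounded gradient and values in $[0,1]$, equal to $1$ on
$V_{r+1}^+$ and to $0$ outside $V_r^+$. The function
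$J(t)=\int\chi u_t\bar v_t\,dx$ satisfies
\[
\frac{J'(t)}{-2\pi i}=\int\chi\,\bigl((D^\circ-D_0)u_t\bigr)\bar v_t\,dx
+\sum_{\nu\in\Sigma}\int\chi(x)\bigl(F_\nu(x-ib\nu)-F_\nu(x)\bigr)dx,
\]
where $F_\nu(x)=u_t(x)v_t^*(x+ib\nu)$.

Let $d(x)=\min_{\al>0}\ip\al x$. The coefficients of $D^\circ-D_0$ are
$O(e^{-2\pi bd(x)})$ on $V_r^+$. Since $F_\nu$ is holomorphic, the last integral
equals
\[
ib\int_0^1d\tau\int(\partial_\nu\chi)(x)\,F_\nu(x-i\tau b\nu)\,dx,
\]
and $d\le r+1$ on the support of $\partial_\nu\chi$. Proposition \ref{unif} and
\eqref{nonstat} therefore give
\[
|J'(t)|\le C\sup_{|y|\le C}
\bigl\|e^{-2\pi bd}\,v_t(\cdot+iy)\bigr\|_{L^2(V^+)}\le Ct^{-2}
\]
uniformly. By Proposition \ref{unit}, $J(t)\to\|h\|^2$ as $t\to\pm\infty$. Thus
\[
\|u_t-\chi v_t\|^2_{L^2(V^+)}\le2\|h\|^2-2\Re J(t)\le C/|t| .
\]
The norm of $(1-\chi)v_t$ on $V^+$ is $O(|t|^{-1})$ by \eqref{nonstat}.
\end{proof}

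\subsection{Completing the proof of Theorem \ref{main}}

Let $b\le1$ and let $g$ be admissible. Choose admissible parameters
$(b_j,g_j)\to(b,g)$ such that $b_j^2<1$ is a quadratic irrational. One may take
$g_j=gQ_j/Q$. By Corollary \ref{normal}, a subsequence of the corresponding
functions $\vf_j$ converges locally uniformly to an entire function $\vf$. Put
$\Phi=\vf/(E\hat E)$. It is $W$-invariant in each variable and satisfies (ii).

By Fatou's lemma, the estimates of Propositions \ref{unif} and \ref{cook} hold
for $\Phi$. In particular Corollary \ref{cons} applies to its wave packets. For
$h\in C_c^\infty(V^+)$ we get
\[
\|\CF h\|=\lim_{t\to\infty}\|\CF h_t\|=\|h\| .
\]
So $\CF$ is an isometry and satisfies (v).

Let $\Phi'$ be another limit of this kind, with transformation $\CF'$.
Corollary \ref{cons} applies to the difference of the wave packets. The norm of
$(\CF-\CF')h_t$ is thus constant, and it tends to zero by (v). Hence
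$\Phi'=\Phi$. The limit is therefore independent of the approximating sequence,
which gives the continuity in (i).

Property (iii) passes to the limit. It shows that the transpose of $\CF$ is the
isometry $\hat\CF$. So $\CF$ is unitary. \qed

\section*{Appendix A: Estimates from complex analysis}

The first lemma controls a function near the walls by its values away from
them. We use the weight \eqref{weight} and fix $v\in V^+$.

\begin{lem}\label{walls}
Let $f$ be $W$-invariant, and let $Ef$ be entire of cubic growth. Then for
$|y|\le Y$
\[
\|(\varrho f)(\cdot+iy)\|_{L^2(V)}\le C_Y\int_\BR e^{-\tau^4/2}\,
\max_{w\in W}\bigl\|(f/c)(\cdot+iw(y+\tau v))\bigr\|_{L^2(V_r^+)}\,d\tau .
\]
If the norm on the left is taken over $V\setminus WV_r^+$ only, the norm on the
right may be taken over $V_r^+\setminus V_{r'}^+$, with $r'$ depending only on
$r$. The constant $C_Y$ is independent of $f$, and of $(b,g)$ in a compact set.
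\end{lem}

\begin{proof}
For $x\in V$ and $\al>0$, each of the two conditions $|\ip\al{x\pm av}|\le r$
confines $a$ to an interval of length $2r/\ip\al v$. So there is $\ell$,
independent of $x$, such that the set
\[
A_x=\{a\in[1,\ell];\ x+av\in WV_r^+\text{ and }x-av\in WV_r^+\}
\]
has measure at least one. Put $r'=r+\ell\max_\al\ip\al v$ and
\[
f^x=f\prod_{\al>0,\ |\ip\al x|\le r'}E_\al(s_\al)
\prod_{\al>0,\ |\ip\al x|>r'}c_\al(s_\al)^{-1}.
\]
Consider the points $x+iy+\zeta v$ with $|\Re\zeta|\le\ell$. At these points the
roots in the second product satisfy $|\Im s_\al|>r$. By \eqref{Mest}, $f^x$ is
therefore holomorphic and of cubic growth in $\zeta$. Cauchy's theorem gives, for
$a\in A_x$,
\[
f^x(x+iy)=\frac1{2\pi i}\int_{\Re\zeta=\pm a}f^x(x+iy+\zeta v)\,
e^{-\zeta^4}\,\frac{d\zeta}\zeta ,
\]
the two lines being oriented as the boundary of the strip between them.

The quotient of $|f^x|$ and $\varrho|f|$ is a product of factors
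$|M_\al(s_\al)|^{-1}$ with $r<|\Im s_\al|\le2r'$. By \eqref{Mest}, this quotient
and its inverse are at most $\exp(C(1+|y|+|\Im\zeta|)^3)$, with $C$ independent
of $x$. At a point $x'$ with $\Re x'\in w^{-1}V_r^+$ one has
\[
(\varrho|f|)(x')\le e^{C(1+|\Im x'|)}\,|(f/c)(wx')|
\]
by \eqref{cest}. All these factors are absorbed by half of the exponent in
$e^{-\zeta^4}$. Averaging over $A_x$ we find that $(\varrho|f|)(x+iy)$ is at most
\[
C_Y\sum_{w,\pm}\int_1^\ell da\int_\BR d\tau\;e^{-\tau^4/2}\,
\mathbf 1_{V_r^+}\bigl(w(x\pm av)\bigr)\,
\bigl|(f/c)\bigl(w(x\pm av)+iw(y+\tau v)\bigr)\bigr| .
\]
Minkowski's inequality gives the first claim. If $x\notin WV_r^+$ then
$x\pm av\notin WV_{r'}^+$, which gives the second.
\end{proof}

The other two lemmas are standard. Let $B\subset V$ be a ball about $0$ on which
all roots are smaller than $1/2$ in absolute value.

\begin{lem}\label{twoconst}
Given $Y$, let $B_Y=\{x+iy;\ x\in B,\ |y|<Y+1\}$. There are $\theta\in(0,1)$ and
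$C$ such that every function $F$ holomorphic on $B_Y$ satisfies
\[
|F(iy)|\le C\,\|F\|_{L^2(B)}^\theta\,\|F\|_{L^2(B_Y)}^{1-\theta},\qquad|y|\le Y.
\]
\end{lem}

\begin{proof}
Normalize $\|F\|_{L^2(B_Y)}=1$, so that $F$ is bounded on compact subsets.
Estimate $\log|F|$ by its Poisson integral over a product of small upper half
discs. Jensen's inequality on the real part of the boundary gives
$|F|\le C\|F\|_{L^2(B)}^{\theta'}$ on a fixed small complex ball. The three spheres
inequality carries this along a finite chain of balls to the points $iy$.
\end{proof}

\begin{lem}\label{cross}
Let $\Om\subset V$ be a cube. Suppose that for a family of entire functions
$\vf(x,\la)$ the norms $\|\vf(x,\cdot)\|_{L^2(\Om)}$ and
$\|\vf(\cdot,x)\|_{L^2(\Om)}$ are bounded for $x$ in each compact subset of
$V_\BC$. Then the family is bounded on compact subsets of $V_\BC\times V_\BC$.
\end{lem}

\begin{proof}
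Expand $\vf=\sum a_{kl}P_k(x)P_l(\la)$, where the $P_k$ are products of normalized
Legendre polynomials on $\Om$. Bernstein's estimate in the first variable gives
$|a_{kl}|\le C_\sigma\sigma^{|k|}$ for every $\sigma>0$. In the second variable it
gives $|a_{kl}|\le C_\sigma\sigma^{|l|}$. Hence
$|a_{kl}|\le C_\sigma\sigma^{(|k|+|l|)/2}$. On a compact set
$|P_k|\le C^{1+|k|}$, and the claim follows by taking $\sigma$ small.
\end{proof}

\section*{Appendix B: Special functions}

We use the double Gamma function $\Ga_b$ and the double sine function
$S_b(s)=\Ga_b(s)/\Ga_b(Q-s)$, as in \cite[Appendix B]{PT}; see also \cite{Eb}.
Both are real on the real axis and invariant under $b\to b^{-1}$. The function
$1/\Ga_b$ is entire of order two, with zeros at $s=-kb-lb^{-1}$ for
$k,l\in\BZ^{\ge0}$. One has $|S_b(s)|=1$ for $\Re s=Q/2$, and
\[
S_b(s+b)=2\sin(\pi bs)\,S_b(s),\qquad
\Ga_b(s+b)=\sqrt{2\pi}\,\frac{b^{bs-1/2}}{\Ga(bs)}\,\Ga_b(s).
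\]
As $\Im s\to\pm\infty$, the product $S_b(s)e^{\pm\frac{\pi i}2s(s-Q)}$ tends to a
constant of modulus one. The convergence is uniform for $b$ and $\Re s$ in
compact sets.

Let $(b,g)$ range over a compact set, and let $r_0>\max|\Im g|$. By the
asymptotics of $S_b$, for real $u$ with $|u|\ge r_0$ the quantity $|c_\al(iu)|$
is comparable to $\exp\bigl(-\pi|u|\sum_\eta\Re(g_{\al,\eta}-\eta)\bigr)$. The
functions $a_\al^{\pm1}$ are bounded for $|\Im s|\ge r_0$. Hence
\begin{equation}\label{cest}
|c_\al(s')|\le e^{C(1+|\Re s|+|\Re s'|)}\,|c_\al(s)|
\qquad\text{if }|\Im s'|=|\Im s|\ge r_0 .
\end{equation}
The functional equations and Stirling's formula give, for each $r_1>r_0$,
\begin{equation}\label{Mest}
|M_\al(s)|^{\pm1}\le\exp\bigl(C(1+|\Re s|)^3\bigr)
\qquad\text{if }r_0\le|\Im s|\le r_1 .
\end{equation}

\end{document}
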